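\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bL}{\mathbf L}
\newcommand{\bK}{\mathbf K}
\newcommand{\bX}{\mathbf X}
\newcommand{\sCW}{\sigma_{\rm CW}}
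\newcommand{\wCW}{w_{\rm CW}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}

\title{Stability thresholds of blow--ups and canonical metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give an asymptotic formula for the coercivity threshold of the K--energy of an extremal polarized manifold blown up along a subscheme of Fano type. The leading term is the Chow stability threshold of a cycle supported on the center. The error has optimal order, and for a smooth center it is bounded by a polynomial in the degree. As an application, as soon as the size of the exceptional divisor is below an inverse polynomial in the degree, the blow--up carries an extremal K\"ahler metric if the center is relatively Chow--stable, and carries none if it is relatively Chow--unstable. An example shows that the formula fails without the Fano type hypothesis.
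\end{abstract}

\section{Introduction and statement of results}

Blowing up is one of the main sources of examples, and of non--examples, in the theory of constant scalar curvature K\"ahler (cscK) and extremal metrics. The obstructions were found by Stoppa \cite{Sto} for points and by Della Vedova \cite{DV} for centers of any dimension. The main theorem of \cite{DV} says that blowing up a polarized family along a flat subscheme of codimension $k$ changes its CM--line to
\begin{equation}\label{eq:DV}
\lambda_{\rm CM}\otimes\lambda_{\rm CW}^{1/r^{k-1}}\otimes O(1/r^{k}),
\end{equation}
where $1/r$ is the size of the exceptional divisor and $\lambda_{\rm CW}$ is a Chow line of the center. Applied to product test configurations, it shows that a Chow--unstable center gives a K--unstable blow--up for $r\gg0$. The formula concerns only those degenerations of the blow--up which are themselves blow--ups, and its error depends on the degeneration and on the center.

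In the other direction, gluing methods give extremal metrics on blow--ups at stable configurations of points \cite{AP,APS,Sze}, with a complete answer for one point \cite{Sze,DS}, and along relatively balanced submanifolds of codimension at least three \cite{SS}. Boucksom--Jonsson--Trusiani \cite{BJT} treat all modifications of Fano type, provided these are equivariant for a maximal torus of the base, so that no Chow condition appears. None of these results controls the range of $r$. Explicit ranges were recently obtained by Denisova--Dervan \cite{DD} in a different situation, that of morphisms with non--positive discrepancies over a uniformly K--stable base.

Here we prove that the expansion \eqref{eq:DV} holds for the \emph{infimum over all degenerations} of the blow--up, with an error of the same order, uniformly in the center.

To state this, let $(M,L)$ be a polarized manifold of dimension $n$ with an extremal metric $\om\in c_1(L)$. Let $K$ be its connected group of Hamiltonian isometries. For $\zeta\in\fk={\rm Lie}(K)$ let $h_\zeta$ be the Killing potential of mean zero and $|\zeta|$ its $L^2$--norm. Let $g_{t\zeta}\in K^{\mathbb C}$ be the gradient flow of $h_\zeta$, scaled so that
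$$\om_\zeta:=g_\zeta^*\om=\om+dd^c\rho_\zeta,\qquad \rho_\zeta=\int_0^1g_{t\zeta}^*h_\zeta\,dt .$$
Fix a torus $T\subset K$ whose Lie algebra $\ft$ contains the extremal vector field. If $\om$ is cscK, $T$ may be trivial. Write the centralizer of $\ft$ in $\fk$ as an orthogonal sum $\fz=\ft\oplus\fp$. On $\fp$ we use the norm $\|\zeta\|=\min_{\xi\in\ft,\,c\in\mathbb R}\int_M|h_{\zeta+\xi}+c|\,\om^n$, which is comparable to $|\zeta|$ uniformly in $T$.

Let $N\subset M$ be a $T$--invariant closed subscheme of codimension $k\ge2$ and dimension $d=n-k$, possibly singular, non--reduced or of mixed dimension, whose blow--up $\pi:Y\to M$ is smooth. Define $F$ by $\cI_N\mathcal O_Y=\mathcal O_Y(-F)$, let $Z=K_{Y/M}$ be the Jacobian divisor, and put
$$L_\e=\pi^*L-\e F,\qquad \e=1/r .$$

\begin{defn}\label{def:m}
$N$ has \emph{complexity at most} $m$, an integer, if:
\begin{itemize}
\item[(a)] $W=H^0(M,\cI_N\otimes L^m)$ generates $\cI_N\otimes L^m$, and every linear system in the closure of the $K^{\mathbb C}$--orbit of $W$ has base locus of dimension at most $d$;
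\item[(b)] $Z\le mF$, and $F$ has multiplicity less than $m$ at every point;
\item[(c)] there is an $m\om$--psh function $\vartheta$ on $M$ such that $\pi^*(m\om+dd^c\vartheta)\ge[Z]$ and $\int_Me^{-(1+1/m)\vartheta}\om^n<\infty$.
\end{itemize}
We say that $N$ is of \emph{Fano type} if such an $m$ exists.
\end{defn}

This happens exactly when $\pi$ is of Fano type in the sense of \cite{BJT}. It includes all smooth centers with multiplicities, for which $m$ is linear in the degree (lemma \ref{lem:compl}).

We attach to $N$ the effective $d$--cycle $\Gamma=\pi_*\big(Z\cdot(-F)^{k-1}\big)$, its Chow energy, its Chow weight and its Chow threshold:
$$\cC(\zeta)=\binom n{k-1}\sum_{j=0}^d\int_\Gamma\rho_\zeta\,\om_\zeta^j\wedge\om^{d-j},\qquad
\wCW(\zeta)=\lim_{t\to+\infty}\frac{\cC(t\zeta)}t,\qquad
\sCW=\inf_{0\ne\zeta\in\fp}\frac{\wCW(\zeta)}{\|\zeta\|}.$$
If $\cI_N=\bigcap_j\cI_{N_j}^{m_j}$ with $N_j$ disjoint submanifolds, then $\Gamma=(k-1)\sum_{\dim N_j=d}m_j^{k-1}N_j$ is, up to a factor, the cycle of \cite{DV}. We call $N$ \emph{relatively Chow--stable} if $\sCW>0$ (which includes the case $\fp=0$) and \emph{relatively Chow--unstable} if $\sCW<0$. For trivial $T$ we drop the word ``relatively''.

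Finally let $\cM$ be the K--energy of $(Y,L_\e)$ relative to $T$, defined on $T$--invariant K\"ahler potentials $\Phi$. Let $\|\Phi\|$ be the $d_1$--distance from $\Phi$ to a base point, modulo $T^{\mathbb C}$ and constants (see section \ref{sec:energy}). The \emph{coercivity threshold} is
$$\sigma(Y,L_\e)=\sup\{s\in\mathbb R\ |\ \cM-s\|\cdot\|\mbox{ is bounded below}\}.$$

\begin{thm}\label{thm:main}
There are constants $C=C(M,L,\om)$ and $c=c(n)$ with the following property. If $N$ has complexity at most $m$ and $r\ge Cm^c$, then
$$\Big|\,\sigma(Y,L_{1/r})-\frac{\sCW}{r^{k-1}}\,\Big|\le\frac{Cm^c}{r^k}\quad\mbox{if }\fp\ne0,\qquad\quad
\sigma(Y,L_{1/r})\ge\frac1{Cm^c}\quad\mbox{if }\fp=0 .$$
\end{thm}

Along the geodesic ray of a test configuration, the slope of the K--energy is at most the suitably normalized Futaki invariant \cite{Li}. Thus, for trivial $T$ and rational $r$, the theorem bounds from below the ratio of the Futaki invariant to the $L^1$--norm for \emph{every} test configuration of the blow--up, whereas \eqref{eq:DV} computes the Futaki invariant of special ones. This has the following consequence.

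\begin{thm}\label{thm:exist}
There are $C=C(M,L,\om)$ and $c=c(n)$ such that the following holds whenever $N$ has complexity at most $m$ and $r\ge Cm^c$.
\begin{itemize}
\item[(i)] Let $\om$ be cscK and $T$ trivial. Then $c_1(L_{1/r})$ contains a cscK metric if $N$ is Chow--stable, and contains none if $N$ is Chow--unstable.
\item[(ii)] Suppose that $T$ lifts to a maximal compact torus of the reduced automorphism group of $Y$. Then $c_1(L_{1/r})$ contains an extremal metric if $N$ is relatively Chow--stable, and contains none if $N$ is relatively Chow--unstable.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:smooth}
Let $\cI_N=\bigcap_j\cI_{N_j}^{m_j}$, where the $N_j$ are disjoint connected submanifolds of codimension at least two, and let $D=\sum_jm_j\deg_LN_j$. Then theorems \ref{thm:main} and \ref{thm:exist} hold with $D$ in place of $m$.
\end{cor}

So, for polarized manifolds and under a Chow stability condition, we remove both the maximal torus hypothesis of \cite{BJT} and the smoothness and codimension hypotheses of \cite{SS}. Moreover the range of $r$ does not shrink when a smooth center degenerates. The constant $C$ involves the coercivity constant of $M$. We have not optimized $c$; one needs $c\ge1$ just to make $L_{1/r}$ ample.

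\begin{ex}[$\mathbb P^n$ blown up at points]
Take $s$ distinct points of $\mathbb P^n$, with $s$ prime to $n+1$, so that they are either stable or unstable. For $r\ge C(n)s^{c(n)}$, however the points are placed, the class of $rH-\sum E_j$ contains a cscK metric if and only if each proper linear subspace $\Pi$ contains fewer than $s(\dim\Pi+1)/(n+1)$ of them.
\end{ex}

Our results do not decide existence when $\sCW=0$. In that case the error term matters, as the next example shows.

\begin{ex}[The order of the error is optimal]
On $(\mathbb P^1\times\mathbb P^1,\mathcal O(1,1))$, with $T$ trivial, take the points $(0,0)$, $(\infty,1)$, $(\infty,\infty)$ with multiplicities $2,1,1$. Both projections of $\Gamma$ are strictly semistable, so $\sCW=0$. The $\mathbb C^\times$--action on the first factor lifts to $Y$. Its Futaki invariant does not change if we move $(\infty,1)$ to $(\infty,0)$. Then $Y$ is toric, and its polygon $\Delta$ is the unit square with corners of sizes $2\e,\e,\e$ removed at $(0,0),(1,0),(1,1)$. With $h=x-\frac12$, the invariant is a fixed multiple of \cite{Don02}
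$$\int_{\partial\Delta}h-\frac{|\partial\Delta|}{|\Delta|}\int_\Delta h=-2\e^2+O(\e^3).$$
Hence $\sigma(Y,L_\e)\le-\e^2/C$.
\end{ex}

Since \eqref{eq:DV} is stated for arbitrary subschemes, one may hope to drop the Fano type hypothesis. This is impossible.

\begin{ex}[An unstable blow--up with no Chow obstruction]
Let $M$ be a cscK threefold without holomorphic vector fields. Blow up a point, and choose eight general lines in the exceptional plane. Blow up their $28$ intersection points, and then the eight strict transforms. The resulting $Y$ has exceptional divisors $S$, $P_i$, $R_j$, coming from the three steps. The surface $S$ is a plane blown up at $28$ points, with $-S|_S=A:=9H-\sum e_i$. The class $A$ is ample, since the $28$ points are cut out by septics, and $K_S\cdot A=1$.

The divisor $F_0=8S+10\sum P_i+9\sum R_j$ is trivial on $S$. The cones of curves of $P_i$ and $R_j$ are spanned by curves in $S$ and by fibers $f$ of the rulings of the $R_j$, and $F_0\cdot f=-1$, $S\cdot f=1$. So $F_x=F_0+xS$ is anti--ample over $M$ for $0<x<1$. For rational $x$, a multiple of $F_x$ is therefore the exceptional divisor of the blow--up of a zero--dimensional subscheme. By \cite{RT}, the deformation of $(Y,\pi^*L-\e F_x)$ to the normal cone of $S$, with parameter $\e(\frac12-x)$, has Futaki invariant a positive multiple of
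$$\int_x^{1/2}\big((Z+S)\cdot F_y^2-Z\cdot F_x^2\big)dy+O(\e)=-\int_x^{1/2}\big(y^2+x^2\,Z\cdot S^2\big)dy+O(\e).$$
For a fixed small $x$ this is negative for all small $\e$. Thus $Y$ is K--unstable in these classes, although $\fp=0$.
\end{ex}

The idea of the proof is to look at a metric on $Y$ from the extremal metric $\om_\zeta$ of $M$ with respect to which it has least entropy. From that point of view the center degenerates as $|\zeta|\to\infty$, and condition (c) deteriorates at a rate $O(|\zeta|)$. We show that (c) is needed only on a set of mass $O(\e^k)$, and this produces the error term. The one--sided use of (c) comes from \cite{BJT}. Entropy is used to control Bergman approximations also in \cite{DZ}, and the auxiliary Monge--Amp\`ere equation in proposition \ref{prop:far} is a device of \cite{CC,GPT}.

\medskip\noindent\emph{Constants.} The letter $C$ denotes positive constants depending only on $(M,L,\om)$, and $P$ denotes numbers of the form $Cm^{c(n)}$. Both may grow from line to line, and we always assume $\e\le1/P$. Constants $C_*$ may depend also on $N,T,m,\e$, but never on $\zeta$ or on a potential. We put $V=L^n$ and fix $q$ with $L^q$ very ample. We normalize $dd^c$ so that $dd^c\log|f|^2=[{\rm div}f]$, and we often omit $\pi^*$.

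\section{Relative Chow stability}

Since $L$ and $L-F/m$ are nef and $F$ is effective, the numbers $L^{n-i}\cdot(L-F/m)^i$ decrease with $i$ and lie in $[0,V]$. By (b),
\begin{equation}\label{eq:mass}
Z\cdot L^{n-1-i}\cdot(L-F/m)^i\le m\,F\cdot L^{n-1-i}\cdot(L-F/m)^i\le m^2V .
\end{equation}
In particular $\deg\Gamma\le P$ and $|\cC(\zeta)|\le P|\zeta|$.

Embed $M$ by $L^q$. By \cite{Zha}, the function $t\mapsto\cC(t\zeta)$ is convex. Moreover $\cC(\zeta)$ differs by a bounded amount from $\binom n{k-1}q^{-d-1}\log\|g_\zeta\cdot{\rm Chow}(\Gamma)\|^2$, where $g_\zeta$ is lifted to $L^q$ according to the normalization $\int h_\zeta\om^n=0$. So $\wCW$ is a multiple of Mumford's weight.

\begin{lem}\label{lem:KN}
If $s<\sCW$, then $\cC-s\|\cdot\|$ is bounded below on $\fp$.
\end{lem}

\begin{proof}
By convexity $\cC(t\zeta)/t$ increases to $\wCW(\zeta)$. So the open sets $\{\zeta\,|\,\cC(t\zeta)>st\}$ increase with $t$ and cover the compact sphere $\|\zeta\|=1$. One of them contains it.
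\end{proof}

\begin{lem}\label{lem:gap}
Suppose that $T$ is trivial, or maximal among the tori of $K$ preserving $N$. If $\sCW\ne0$, then $|\sCW|\ge1/P$.
\end{lem}

\begin{proof}
Each $\zeta\in\fp$ lies in the Lie algebra $\ft'$ of a maximal torus $T'\supset T$ of $K$. These tori are conjugate and have dimension at most $n$, so we use on all of them the same rational coordinates. In these coordinates the barycenter of the moment map and the $L^2$--product are rational, being leading coefficients of weight polynomials \cite{Don05}. Call a linear form \emph{small} if its coefficients are rational, with numerators and denominators bounded by $P$.

On $\ft'$ the function $\wCW$ is the maximum of finitely many small linear forms, given by the weights of the Chow form. The subspace $\ft\subset\ft'$ is cut out by small forms. This is clear if $T$ is trivial. Otherwise $\ft$ is the common kernel of the differences of the weights occurring in the Pl\"ucker vector of $W$, and these have size at most $Cm\dim W\le P$. By Cramer's rule, $\fp\cap\ft'=\ft^\perp$ is cut out by small forms too.

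The minimum of $\wCW$ on the intersection of $\ft^\perp$ with a facet of the unit cube is thus the value of a linear program with small constraints in at most $n+1$ variables. By Cramer's rule again, it is zero or has absolute value at least $1/P$. If $\sCW>0$ all these minima are positive, and if $\sCW<0$ one of them is negative. The lemma follows.
\end{proof}

\begin{lem}\label{lem:compl}
$N$ is of Fano type if and only if $\pi$ is of Fano type in the sense of \cite{BJT}. In the situation of corollary \ref{cor:smooth}, $N$ has complexity at most $nq^{n+1}D$.
\end{lem}

\begin{proof}
Conditions (a) and (b) always hold for large $m$, the first by uniform regularity on the Hilbert scheme. The condition of \cite{BJT} asks for a finite measure on $Y$ with quasi--psh weight and Ricci current bounded below by a multiple of $-\pi^*\om$. Writing this measure as $\pi^*(e^{-\vartheta}\om^n)$, we get (c) with exponent $1$, for large $m$. The exponent can be increased by the openness theorem \cite{Bern}.

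Now let the $N_j$ be smooth, of codimension $k_j$ and of degree $D_j\le q^n\deg_LN_j$ in the embedding by $L^q$. Put $m=nq^{n+1}D$. Each $N_j$ is cut out, as a scheme, by the hypersurface cones $x\mapsto{\rm Chow}(N_j)(\Pi\wedge x)$ with linear vertex $\Pi$, which have degree $D_j$ \cite{Mum}. Taking products, $\cI_N\otimes L^m$ and $\prod_j\cI_{N_j}^{k_j-1}\otimes L^m$ are globally generated.

Along a sequence of translates we may assume that the Chow forms of the $N_j$ converge. The cones then converge to cones over the limit cycles, and these have no common zero off the limit cycles. This proves (a). Condition (b) is clear, as $F=\sum m_jE_j$ and $Z=\sum(k_j-1)E_j$. For (c) take $\vartheta=\log\sum|t_i|^2$, with $t_i$ generating $\prod_j\cI_{N_j}^{k_j-1}\otimes L^m$, and note that $(1+1/m)(k_j-1)<k_j$.
\end{proof}

\section{Energy functionals}\label{sec:energy}

We collect the analytic facts that we need. Let $\Om$ be a $T$--invariant K\"ahler form on $M$ or $Y$. For a continuous $\Om$--psh function $a$ put $\Om_a=\Om+dd^ca$ and $\MA(a)=\Om_a^n$. If $\theta$ is a closed $(1,1)$--form or a divisor, set
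$$E^\theta(a)=\sum_{j=0}^{n-1}\int a\,\theta\wedge\Om_a^j\wedge\Om^{n-1-j}.$$
We add a subscript $\Om$ when the base form is in doubt. Integration by parts gives
\begin{equation}\label{eq:ibp}
E^\theta(a)-E^\theta(b)=\sum_{j=0}^{n-1}\int(a-b)\,\theta\wedge\Om_a^j\wedge\Om_b^{n-1-j},\qquad E^{dd^cf}(a)=\int f\,(\MA(a)-\Om^n),
\end{equation}
where $f$ may be quasi--psh. If $\theta\ge0$, then $E^\theta$ is increasing and the summands in its definition decrease with $j$.

We fix moment maps by the rule that the $\xi$--component for $\om+dd^cu$ is $h_\xi+\frac d{dt}\big|_{0}g_{t\xi}^*u$, for $\xi\in\ft$. We apply it also to forms on $Y$, where $u$ has logarithmic poles along $F$. The moment image of a K\"ahler form in $c_1(L_\e)$ then lies in the polytope of $M$, as one sees by truncating $u$. For an affine function $\ell$ on $\ft^*$ let $|\ell|$ be its sup--norm on that polytope, and let $\ell(\Om)$ be its composition with the moment map of $\Om$. Put
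$$E_\ell(a)=\int_0^1dt\int a\,\ell(\Om_{ta})\MA(ta),\qquad E=E_1 .$$
The functional with differential $(\ell(\Om_a)-{\rm Scal}(\Om_a))\MA(a)$ is given by the Chen--Tian formula
\begin{equation}\label{eq:CT}
\cM^\ell(a)=\int\log\frac{\MA(a)}{\Om^n}\MA(a)-E^{\Ric\Om}(a)+E_\ell(a).
\end{equation}
There is a unique $\ell$ for which it is invariant under constants and $T^{\mathbb C}$, namely the one for which $\ell(\Om)$ is the $L^2$--projection of the scalar curvature \cite{FM}. We call it $\ell_M$ on $(M,L)$ and $\ell_Y$ on $(Y,L_\e)$. The corresponding functionals are the relative K--energies $\cM_M$ and $\cM$.

\medskip\noindent\emph{Distances.} Darvas' metric is $d_1(a,b)=E(a)+E(b)-2E(p)$, where $p$ is the largest $\Om$--psh function below $\min(a,b)$. Let $\bar d$ be the induced distance modulo constants. In this paragraph $\lesssim$ hides constants depending only on $n$. By \cite{Dar} and the comparison principle,
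\begin{equation}\label{eq:d1}
d_1(a,b)\lesssim\int(a-b)_+\MA(b)+\int(b-a)_+\MA(a).
\end{equation}
Let $\alpha=2^{-n}$ and $I(a,b)=\int(a-b)(\MA(b)-\MA(a))$. If $d_1(a,0),d_1(b,0)\le R$ and $-\Om\le\theta\le\Om$, then
\begin{gather}
|E^\theta(a)-E^\theta(b)|\lesssim d_1(a,b)^\alpha R^{1-\alpha},\qquad |E_\ell(a)-E_\ell(b)|\le|\ell|\,d_1(a,b),\label{eq:hold}\\
d_1(a,b)\lesssim\int|a-b|\,\Om^n+I(a,b)^\alpha R^{1-\alpha}.\label{eq:dI}
\end{gather}
For \eqref{eq:hold} see \cite[Theorem 1.2]{BJT} and \cite[Section 2]{He}. The proof of the former recalls the estimate $|\int(a-b)(\MA(a')-\Om^n)|\lesssim I(a,b)^\alpha R^{1-\alpha}$ for $d_1(a',0)\le R$. Applying it to the pairs $(\max(a,b),a)$ and $(\max(a,b),b)$, whose $I$'s add up to $I(a,b)$, gives \eqref{eq:dI}.

\medskip\noindent\emph{Monge--Amp\`ere equations.} A measure of the right mass with $L^p$ density, $p>1$, is $\MA(a)$ for a unique continuous $a$ with $\sup a=0$, and $a$ depends continuously on the density in the uniform norm \cite{Kol}. If $o$ is a smooth function, the largest $\Om$--psh function $p\le o$ is $C^{1,1}$, and \cite{Berm,Tos}
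\begin{equation}\label{eq:env}
\MA(p)=\mathbf 1_{\{p=o\}}(\Om+dd^co)^n .
\end{equation}
We may allow $o\to+\infty$ along a divisor: the competitors are uniformly bounded above, so $o$ can be truncated.

\medskip\noindent\emph{Entropy.} For a measure $\mu=f\om_\zeta^n$ on $M$ and a Borel set $A$, put
$$H_\zeta(\mu,A)=\int_A(f\log f-f+1)\,\om_\zeta^n\ge0 .$$
If $\mu(M)\le V$, this differs from $\int_A\log f\,d\mu$ by at most $V$. Young's inequality gives
\begin{equation}\label{eq:young}
\int_Ah\,d\mu\le H_\zeta(\mu,A)+\int_Me^h\om_\zeta^n .
\end{equation}
Since Tian's $\alpha$--invariant is positive \cite{Tia}, it follows that
\begin{equation}\label{eq:alpha}
\int|a|\,d\mu\le C\,(H_\zeta(\mu,M)+1)\qquad\mbox{for all $\om_\zeta$--psh $a$ with $\sup a=0$}.
\end{equation}

\medskip\noindent\emph{The orbit of $\om$.} Integrating the flow gives
\begin{equation}\label{eq:flow}
|\rho_\zeta|\le C|\zeta|,\qquad |d\rho_\zeta|_\om\le Ce^{C|\zeta|},\qquad e^{-C|\zeta|}\om\le\om_\zeta\le e^{C|\zeta|}\om .
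\end{equation}
The path $\rho_{t\zeta}+tc$ is a smooth geodesic, so $d_1(\rho_\zeta+c,0)=\int|h_\zeta+c|\om^n$. The metrics $\om_\zeta$, $\zeta\in\fk$, form a symmetric space of non--positive curvature with ${\rm dist}(\om,\om_\zeta)=|\zeta|$. By homogeneity its distance is comparable to $\bar d$.

\begin{lem}\label{lem:coer}
There is $c_0\in(0,1]$, depending only on $(M,L,\om)$, with the following property. For each continuous $T$--invariant $\om$--psh function $a$ of finite entropy there is $\zeta'\in\fz$ with
$$\cM_M(a)\ge c_0H_{\zeta'}(\MA(a),M)-C,\qquad \bar d(a,\rho_{\zeta'})\le C\min_{\zeta\in\fk}\bar d(a,\rho_\zeta).$$
\end{lem}

\begin{proof}
Let $R$ be the minimum, attained at $\zeta$. On potentials invariant under the extremal field, the relative K--energy is proper modulo the centralizer of that field, with linear growth by convexity (\cite{BDL} in the cscK case, \cite[Theorem 2]{He} in general). That is, $\cM_M(a)\ge R/C-C$.

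Since $a$ is $T$--invariant, the $T$--orbit of $\om_\zeta$ in the symmetric space has diameter at most $CR$. Its circumcenter is fixed by $T$, so it is $\om_{\zeta'}$ with $\zeta'\in\fz$, and $\bar d(a,\rho_{\zeta'})\le CR$. Now $\cM_M(\rho_{\zeta'})=0$, so \eqref{eq:CT} and \eqref{eq:hold}, based at $\om_{\zeta'}$, give $\cM_M(a)\ge H_{\zeta'}(\MA(a),M)-CR-C$. A convex combination of the two lower bounds eliminates $R$.
\end{proof}

\section{K--energy of blow--ups}

\subsection{Reference metrics}

Let $\zeta\in\fz$. Give $L^m$ a metric of curvature $m\om_\zeta$, and let $s_i$ be a basis of $W$ which is $L^2$--orthonormal for the volume form $\om_\zeta^n$. Put $\psi_\zeta=\log\sum|s_i|^2+{\rm const}$, normalized by $\sup\psi_\zeta=0$. This function is $T$--invariant, and $|\psi_\zeta-\psi_0|\le Cm|\zeta|$ by \eqref{eq:flow}. On $Y$ the form
$$\chi_\zeta=\om_\zeta+\tfrac1m\big(dd^c\psi_\zeta-[F]\big)$$
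is smooth and semipositive. Since $Y$ embeds in $M\times\mathbb P(W^*)$, the form
$$\Om_\zeta^\delta=(1-m\delta)\,\om_\zeta+m\delta\,\chi_\zeta\in c_1(L_\delta),\qquad 0<\delta\le\tfrac1{2m},$$
is K\"ahler. We write
$$\tau=m\e,\qquad \Om_\zeta=\Om_\zeta^\e=\Om_0+dd^c\f_\zeta,\qquad \f_\zeta=\rho_\zeta+\e(\psi_\zeta-\psi_0).$$
For $\xi\in\ft$ we have $g_\xi^*\Om_\zeta=\Om_{\zeta+\xi}$.

\emph{In the rest of this section we drop the index $\zeta$ from $\om,\psi,\chi,\Om,\Om^\delta$. The original extremal metric is called $\om_0$.} Estimates on $(M,\om)$ are uniform in $\zeta$, because $g_\zeta$ is a $T$--equivariant holomorphic isometry onto $(M,\om_0)$.

We use two elementary facts. First, $F$ and $Z$ map to a set of dimension $d$. So on them \emph{a product of $n-1$ forms of type $(1,1)$ vanishes unless at least $k-1$ factors are not pulled back from $M$}. With \eqref{eq:mass} this gives
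\begin{equation}\label{eq:smallmass}
(F+Z)\cdot L_\delta^j\cdot L^{n-1-j}\le P\delta^{k-1}.
\end{equation}
Second, let $\theta_j$ and $\theta_j'=\theta_j+dd^ca_j$ be positive, with $a_j$ bounded, in classes $c_1(L-s_jF)$ with $0\le s_j\le1/m$. Integration by parts gives the Chern--Levine--Nirenberg inequality
\begin{equation}\label{eq:CLN}
\Big|\int\psi\,(\theta_1'\wedge\dots\wedge\theta'_n-\theta_1\wedge\dots\wedge\theta_n)\Big|\le2mV\sum_j\sup|a_j| ,
\end{equation}
and the same holds for $\psi_0$.

\begin{lem}\label{lem:psi}
The quantities $\int|\psi|\,(\Om^\delta)^j\wedge\om^{n-j}$ and $\delta\int|\psi|\,\chi\wedge(\Om^\delta)^{n-1}$ are at most $P\delta^k|\zeta|+C_*$.
\end{lem}

\begin{proof}
Let $J_i=\int|\psi|\chi^i\wedge\om^{n-i}$. From $|\psi|\le|\psi_0|+Cm|\zeta|$ and \eqref{eq:CLN} we get $J_i\le P|\zeta|+C_*$. After expanding $\Om^\delta$, it remains to prove that $J_i\le C_*$ for $i\le k-1$.

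Transporting by $g_\zeta$, we may keep $\om$ fixed and let $W$ vary in its orbit. By compactness it is enough to work near a point $W_\infty$ of the orbit closure. Its base locus $S$ has dimension less than $n-i$, so there are $n-i$ sections $l_j$ of $L^q$ with no common zero on $S$. A smooth truncation $a$ of $\frac1q\log\sum|l_j|^2$ is $\om$--psh and satisfies $\om_a^{n-i}=0$ on a neighborhood $U$ of $S$. For $W$ near $W_\infty$ the function $\psi$ is uniformly bounded off $U$. Hence $\int|\psi|\chi^i\wedge\om_a^{n-i}$ is bounded, and so is $J_i$ by \eqref{eq:CLN}.
\end{proof}

\begin{lem}\label{lem:mean}
Let $p$ be $\Om^\delta$--psh, $y\in Y$ and $0<s\le1$. Let $U$ be the preimage of the $\om$--ball of radius $s$ about $\pi(y)$. Then
$$p(y)\le\sup_U\,(p+\delta\psi)-m\delta\log s^2+P\delta|\zeta|+C_* .$$
\end{lem}

\begin{proof}
Fix a finite atlas of $Y$, and consider the coordinate ball about $y$ of radius $\varrho=se^{-C|\zeta|}/C_*$. By \eqref{eq:flow} it lies in $U$, and $\rho_\zeta$ oscillates by at most $1$ on it. The Lelong numbers of $[F]$ are less than $m$. By compactness, so are its mass ratios on all coordinate balls of radius at most $1/C_*$. By Jensen's formula, the mean of $\psi_0$ on our ball is thus at least $m\log\varrho^2-C_*$. Now apply the sub--mean value inequality to the $\Om_0^\delta$--psh function $(p+\delta\psi)+\rho_\zeta-\delta\psi_0$, and use $|\psi-\psi_0|\le Cm|\zeta|$ at $y$.
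\end{proof}

Let $\Phi=\f_\zeta+\f$ be a $T$--invariant K\"ahler potential for $\Om_0$, and let $\mu=\Om_\f^n$, regarded also as a measure on $M$. We have $dd^c\log(\om_0^n/\Om_0^n)=[Z]+\Ric\Om_0-\Ric\om_0$. So, after changing $\cM^\ell$ by a constant, \eqref{eq:ibp} and \eqref{eq:CT} give
\begin{equation}\label{eq:dec}
\cM^\ell(\Phi)=f_\ell(\zeta)+\int\log\frac\mu{\om^n}\,d\mu-E_\Om^{\Ric\om}(\f)+E_{\Om,\ell}(\f)+E^Z_\Om(\f),
\end{equation}
where
$$f_\ell(\zeta)=\int\log\frac{\om^n}{\om_0^n}\,\Om^n-E_{\Om_0}^{\Ric\om_0}(\f_\zeta)+E_{\Om_0,\ell}(\f_\zeta)+E^Z_{\Om_0}(\f_\zeta).$$
The next statement is a uniform metric version of \eqref{eq:DV}.

\begin{prop}\label{prop:ref}
We have $|\ell_Y-\ell_M|\le P\e^{k-1}$. For $\zeta\in\fp$,
$$|f_{\ell_Y}(\zeta)-\e^{k-1}\cC(\zeta)|\le P\e^k|\zeta|+C_* .$$
\end{prop}

\begin{proof}
Let first $\zeta\in\fz$, and write $\equiv$ for equality up to $P\e^k|\zeta|+C_*$. Consider pairs $A_i=(\theta_i,a_i)$ of a closed form and a smooth function, with $\theta_i'=\theta_i+dd^ca_i$. For a cycle $S$, the energy pairing
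$$\langle A_0,\dots,A_l\rangle_S=\sum_i\int_Sa_i\,\theta_0\wedge\dots\wedge\theta_{i-1}\wedge\theta'_{i+1}\wedge\dots\wedge\theta'_l$$
is symmetric and multilinear. Put
$$\bL=(\om_0,\rho_\zeta),\qquad \bX=\big(\chi_0,\rho_\zeta+\tfrac1m(\psi-\psi_0)\big),\qquad \bK=\big(-\Ric\om_0,\log(\om^n/\om_0^n)\big),$$
and $\bL_\e=(1-\tau)\bL+\tau\bX=(\Om_0,\f_\zeta)$. All these functions are bounded by $C|\zeta|$, and
$$f_\ell(\zeta)=\langle\bK,\bL_\e^n\rangle_Y+E_{\Om_0,\ell}(\f_\zeta)+\langle\bL_\e^n\rangle_Z .$$

Expand the last term in powers of $\bX$. The term $\langle\bX^i,\bL^{n-i}\rangle_Z$ vanishes for $i<k-1$, and it is at most $P|\zeta|$ in absolute value by \eqref{eq:mass}. For $i=k-1$, integration along the fibers shows that it equals $m^{1-k}\langle\bL^{d+1}\rangle_\Gamma$. Hence $\langle\bL_\e^n\rangle_Z\equiv\e^{k-1}\cC(\zeta)$.

For the other terms, the Poincar\'e--Lelong formula gives
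\begin{equation}\label{eq:PL}
\langle\bL_\e-\bL,A_1,\dots,A_l\rangle_Y=\e\Big(\int\psi\bigwedge\theta_i'-\int\psi_0\bigwedge\theta_i-\langle A_1,\dots,A_l\rangle_F\Big).
\end{equation}
Let each $A_i$ be $\bL$ or $\bL_\e$, except that one may be $\bK$. Since $-C\om\le\Ric\om\le C\om$, lemma \ref{lem:psi} and \eqref{eq:smallmass} show that \eqref{eq:PL} is $\equiv0$. Telescoping, $\langle\bK,\bL_\e^n\rangle_Y\equiv\langle\bK,\bL^n\rangle_Y$ and $E_{\Om_0}(\f_\zeta)\equiv E_{\om_0}(\rho_\zeta)$.

If $\ell$ is the linear function given by $\xi\in\ft$, replace each form by its equivariant extension, that is, by its sum with the $\xi$--component of its moment map. Integration by parts, and with it \eqref{eq:PL}, remains valid (cf.\ \cite[Section 3]{BJT}), and $(n+1)(n+2)E_{\Om_0,\ell}(\f_\zeta)=\langle\bL_\e^{n+2}\rangle_Y$. The integrands are those just estimated, multiplied by a function bounded by $|\ell|$. So $E_{\Om_0,\ell}(\f_\zeta)\equiv E_{\om_0,\ell}(\rho_\zeta)$ for all affine $\ell$ with $|\ell|\le C$. As $\langle\bK,\bL^n\rangle_Y+E_{\om_0,\ell_M}(\rho_\zeta)=\cM_M(\rho_\zeta)=0$, we obtain
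\begin{equation}\label{eq:f}
f_\ell(\zeta)\equiv\e^{k-1}\cC(\zeta)+E_{\om_0,\ell-\ell_M}(\rho_\zeta)=\e^{k-1}\cC(\zeta)+\int h_\zeta\,(\ell-\ell_M)(\om_0)\,\om_0^n .
\end{equation}

The computation is the same if a constant $c$ is added to $\rho_\zeta$, with $|\zeta|+|c|$ in place of $|\zeta|$. Let $\xi\in\ft$ and $\ell'(\om_0)=h_\xi+c$. The function $t\mapsto\cM^{\ell_M}(\f_{t\xi}+tc)$ is affine, with slope $\int(\ell'\cdot(\ell_M-\ell_Y))(\Om_0)\,\Om_0^n$. Along this path the entropy term in \eqref{eq:dec}, with $\f=0$, is constant. So by \eqref{eq:f} the slope is at most $P\e^{k-1}|\ell'|$. On the other hand $\int\ell'(\Om_0)^2\Om_0^n\ge|\ell'|^2/C$, because $\Om_0\ge\om_0/2$ and $|\ell'(\Om_0)-\ell'(\om_0)|\le2\tau|\ell'|$. Taking $\ell'=\ell_M-\ell_Y$ proves the first claim. The second follows from \eqref{eq:f}, whose last integral vanishes for $\zeta\in\fp$.
\end{proof}

\subsection{The contribution of the exceptional divisor}

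Fix $\Phi=\f_\zeta+\f$ and $\mu$ as above. The function $u=\f+\e\psi$ is $\om$--psh on $M$, and $\mu=\om_u^n$ off $N$. We normalize $\Phi$ by $\sup u=0$. Write $H(A)=H_\zeta(\mu,A)$ and
$$\cH=H(M)+\e^k|\zeta|+H_*,\qquad \eta=\frac{c_0}{16m}.$$
Here $H_*$ is a constant of type $C_*$. It is chosen last, so large that all additive constants arising in the next two propositions are at most $\e\cH$. By \eqref{eq:alpha} and lemma \ref{lem:psi},
\begin{equation}\label{eq:basic}
\int|u|\,d\mu\le C\cH,\qquad\int|\psi|\,d\mu\le Cm\cH,\qquad\int|\psi|\,\Om^n\le P\cH,\qquad d_1(\f,0)\le C\cH .
\end{equation}
The last bound follows from \eqref{eq:d1} and $u\le\f\le\e|\psi|$. Functionals on $Y$ are based at $\Om$ unless we say otherwise.

\begin{prop}\label{prop:near}
There is a $T$--invariant Borel set $A$ with $\mu(A)\le P\e^k$ such that
$$E^Z(\f)\ge-\frac m{m+1}H(A)-3\eta\cH-P\e^k|\zeta| .$$
\end{prop}

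\begin{proof}
Let $\delta=\Lambda\e$, where $2\le\Lambda\le P$ is fixed in step 3.

\emph{Step 1: a rough bound in the class $L_\delta$.} Let $p$ be the largest $\Om^\delta$--psh function with $p+\delta\psi\le u$. By \eqref{eq:env}, $(\Om^\delta_p)^n$ is the restriction of $\mu$ to the set where equality holds. In this step functionals are based at $\Om^\delta$. From $[F]=dd^c\psi+\frac m{1-m\delta}(\Om^\delta-\chi)$ we get
$$E^F(p)=\int\psi\,\big((\Om_p^\delta)^n-(\Om^\delta)^n\big)+\frac m{1-m\delta}\big(E^{\Om^\delta}(p)-E^\chi(p)\big).$$
The integral is at least $-\int|\psi|d\mu$. Next, $E^{\Om^\delta}(p)\ge n\int p\,(\Om_p^\delta)^n\ge-n\int|u|d\mu$. Finally $E^\chi(p)\le n\int p\,\chi\wedge(\Om^\delta)^{n-1}$, where $p\le\delta|\psi|$. By \eqref{eq:basic} and lemma \ref{lem:psi},
\begin{equation}\label{eq:rough}
E^F_{\Om^\delta}(p)\ge-Cm\cH-P\delta^k|\zeta| .
\end{equation}

\emph{Step 2: a Bergman potential.} Let $\beta=\lfloor1/(2m\delta)\rfloor$. We use Demailly's consequence of the Ohsawa--Takegoshi theorem (\cite{Dem}, \cite[Appendix]{GZ}): there is an integer $b=b(M,L,\om_0)\ge0$ such that
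$$B(x):=\sup\Big\{|s(x)|^2\ \Big|\ s\in H^0(M,L^{\beta+b}),\ \int|s|^2e^{-\beta u}\om^n\le1\Big\}\ge e^{\beta u(x)}/C_* .$$
The function $B$ is the sum of the squared norms of an orthonormal basis, so $\int Be^{-\beta u}\om^n\le C_*$. As $u\le0$, the sections above have unweighted $L^2$--norm at most one. Hence $B\le B_*$ for a constant $B_*\ge1$ of type $C_*$, and $\sqrt B$ is $C_*$--Lipschitz for $\om$. Put
$$v=\frac1{\beta+b}\log\frac B{B_*}\le0 .$$
This is a $T$--invariant $\om$--psh function.

On the $\om$--ball of radius $s$ about $x=\pi(y)$ we have $e^{\beta u}\le C_*(B(x)+s^2)$. By lemma \ref{lem:mean},
$$p(y)\le\tfrac1\beta\log(B(x)+s^2)-m\delta\log s^2+P\delta|\zeta|+C_* .$$
Since $\beta m\delta\le\frac12$, letting $s\to0$ shows that $B(x)>0$. So $v$ is smooth. Taking $s^2=B(x)/B_*$ gives
$$p\le\tfrac12v+P\delta|\zeta|+C_*\qquad\mbox{on }Y .$$
The function $v/2$ is $\Om^\delta$--psh. By monotonicity and \eqref{eq:smallmass}, it also satisfies \eqref{eq:rough}.

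\emph{Step 3: return to the class $L_\e$.} The function $v'=(1-\tau)v$ is $\Om$--psh, and
$$\Om_{v'}\le\om_v+\tau\chi,\qquad\Om\le\om+\tau\chi,\qquad2\,\Om^\delta_{v/2}\ge\om_v+\Lambda\tau\chi,\qquad2\,\Om^\delta\ge\om+\Lambda\tau\chi .$$
On $F$, every non--zero monomial of degree $n-1$ in $\om,\om_v,\chi$ contains $\chi^{k-1}$. Since $v\le0$ and $Z\le mF$, we conclude that
$$E^Z_\Om(v')\ge2^nm\Lambda^{1-k}E^F_{\Om^\delta}(v/2)\ge-Cm^2\Lambda^{-1}\cH-P\Lambda\e^k|\zeta| .$$
We fix $\Lambda=Cm^2/\eta$, so that the first term is $-\eta\cH$. By \eqref{eq:smallmass}, $nZ\cdot L_\e^{n-1}\le P_0\e^{k-1}$ with $1\le P_0\le P$. Put $t=\eta\cH/(P_0\e^{k-1})\ge2$ and $v''=v'-t$. Then
\begin{equation}\label{eq:v}
E^Z(v'')\ge-2\eta\cH-P\e^k|\zeta| .
\end{equation}

\emph{Step 4: the set $A$.} The function $h=(\beta+b)v-\beta u$ has $\int e^h\om^n\le C_*$, so $\int h_+d\mu\le2\cH$ by \eqref{eq:young}. Moreover
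$$v'-\f\le v'-u\le h_+/\beta+(\tau+b/\beta)|u| .$$
Hence $\int(v'-\f)_+d\mu\le P\e\cH$. The set $A=\{\f<v''+1\}$ therefore has $\mu(A)\le P\e\cH/(t-1)\le P\e^k$.

\emph{Step 5: use of condition (c).} Let $\f'=v''+\kappa(\f-v'')$, where $\kappa\ge0$ is smooth, convex and non--decreasing, with $\kappa(x)=x$ for $x\ge1$. Then $\f'$ is smooth and $\Om$--psh, it equals $\f$ off $A$, and
$$\max(\f,v'')\le\f'\le\f+(v'-\f)_+ .$$
So $d_1(\f,\f')\le P\e\cH$ by \eqref{eq:d1}. Put $\vartheta_\zeta=\vartheta-m\rho_\zeta-\sup(\vartheta-m\rho_\zeta)\le0$, so that $[Z]\le m\om+dd^c\vartheta_\zeta$ on $Y$. As $\f'\ge\f$, formulas \eqref{eq:ibp} and \eqref{eq:hold} give
\begin{align*}
E^Z(\f')-E^Z(\f)&\le m\big(E^\om(\f')-E^\om(\f)\big)+\int_A\vartheta_\zeta\,\big(\MA(\f')-\mu\big)\\
&\le P\e^\alpha\cH+\int_A|\vartheta_\zeta|\,d\mu .
\end{align*}
By (c) and \eqref{eq:flow}, $Q:=\log\int e^{-(1+1/m)\vartheta_\zeta}\om^n\le Cm|\zeta|+C_*$. Applying \eqref{eq:young} to $(1+1/m)|\vartheta_\zeta|-Q$, we get
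$$\int_A|\vartheta_\zeta|\,d\mu\le\frac m{m+1}\big(H(A)+1+Q\mu(A)\big)\le\frac m{m+1}H(A)+P\e^k|\zeta|+C_* .$$
Since $E^Z(\f')\ge E^Z(v'')$ and $P\e^\alpha\cH+C_*\le\eta\cH$, the proposition follows from \eqref{eq:v}.
\end{proof}

\subsection{The contribution of the base}

Put $\cR_Y=-E_\Om^{\Ric\om}+E_{\Om,\ell_Y}$ on $Y$ and $\cR_M=-E_\om^{\Ric\om}+E_{\om,\ell_M}$ on $M$. The entropy of $A$ has been used above, so we need the coercivity of $\cM_M$ without it.

\begin{prop}\label{prop:far}
Suppose that $H_\zeta(\mu,M)\le H_{\zeta'}(\mu,M)+1$ for all $\zeta'\in\fz$. If $A$ is a $T$--invariant Borel set with $\mu(A)\le\e$, then
$$H(M\setminus A)+\cR_Y(\f)\ge c_0H(M\setminus A)-\eta\cH .$$
\end{prop}

\begin{proof}
Call a quantity \emph{negligible} if its absolute value is at most $P\e^\gamma\cH$ for some $\gamma=\gamma(n)>0$. It is enough to prove the inequality with a negligible error in place of $\eta\cH$. Note that $\mu$ is smooth on $Y$, so it has $L^p$ density on $M$ for some $p>1$. Put $t=\e^{-1/2}\cH$; then $P\e t$ is negligible.

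\emph{Step 1: $\int(-t-u)_+d\mu$ is negligible.} By \eqref{eq:basic} we may replace $u$ by $\f$. The set $U=\{\f<-t\}\subset\{u<-t\}$ has $\mu(U)\le C\e^{1/2}$, and we may assume it is not empty. On $M$, solve $\om_a^n=V\mathbf 1_U\mu/\mu(U)$ with $\sup a=0$. Let $\lambda=(2\mu(U)/V)^{1/n}\le\frac12$. On $Y$ we have $\Om_{\lambda a}^n\ge\lambda^n\om_a^n=2\cdot\mathbf 1_U\mu$. On the open set $U'=\{\f<\lambda a-t\}\subset U$ the comparison principle gives $2\mu(U')\le\mu(U')$. So $U'$ is empty. Thus $\int(-t-\f)_+d\mu\le\lambda\int|a|d\mu\le C\e^{1/2n}\cH$ by \eqref{eq:alpha}.

Let $A'=A\cup\{u\le-2t\}$ and $s=V-\mu(M\setminus A')$. Since $V-\mu(M)\le n\tau V$, step 1 shows that $st$ is negligible. In particular $s\le P\e^{1/2}$.

\emph{Step 2: passage to a bounded potential on $M$.} Let $w=\kappa(u)$, where $\kappa\ge-3t$ is smooth, convex, non--decreasing, constant near $-\infty$, and $\kappa(x)=x$ for $x\ge-2t$. Then $w$ is a smooth $\om$--psh function on $M$, and $w'=(1-\tau)w$ is $\Om$--psh on $Y$. We have
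$$w'-\f\le(-2t-u)_++3\tau t,\qquad\f-w'\le\e|\psi| .$$
By \eqref{eq:CLN} and \eqref{eq:basic}, $\e\int|\psi|\,\Om_{w'}^n\le P\e(\cH+t)$. So $d_1(\f,w')$ is negligible by \eqref{eq:d1} and step 1, and $\cR_Y(\f)-\cR_Y(w')$ is negligible by \eqref{eq:hold}.

For $0\le x\le1$ we have $\Om_{xw'}=(1-\tau)\om_{xw}+\tau\chi$, with the same relation between moment maps. Expanding in $\tau$ and using $|\ell_Y-\ell_M|\le P\e$, we get $|\cR_Y(w')-\cR_M(w)|\le P\e t$.

\emph{Step 3: removal of $A'$.} Let $\nu$ be the restriction of $\mu$ to $M\setminus A'$. Solve $\om_{w_1}^n=\frac V{V-s}\nu$ with $\sup w_1=0$. The solution is $T$--invariant by uniqueness. The measure $\om_w^n-\nu$ is positive, of mass $s$. Since $w,w_1\le0$,
$$I(w,w_1)\le\frac s{V-s}\int|w_1|\,d\nu+3st ,$$
which is negligible by \eqref{eq:alpha}. By \eqref{eq:d1}, both $d_1(w,0)$ and $d_1(w_1,0)$ are at most $C\cH$. Also $\int|w-w_1|\om^n\le C$. By \eqref{eq:dI} and \eqref{eq:hold}, $\cR_M(w)-\cR_M(w_1)$ is negligible. The entropy of $\om_{w_1}^n$ differs from $H(M\setminus A')$ by a negligible amount. So, up to a negligible error,
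$$H(M\setminus A')+\cR_Y(\f)=\cM_M(\rho_\zeta+w_1).$$

\emph{Step 4: coercivity on $M$.} Lemma \ref{lem:coer} gives $\zeta'\in\fz$ with ${\rm dist}(\om_\zeta,\om_{\zeta'})\le C\cH$ and
$$\cM_M(\rho_\zeta+w_1)\ge c_0H_{\zeta'}(\mu,M\setminus A')-C .$$
By \eqref{eq:flow}, $H_{\zeta'}(\mu,A')\le H(A')+Cs\cH+C$. The hypothesis on $\zeta$ then yields
$$H_{\zeta'}(\mu,M\setminus A')\ge H(M\setminus A')-Cs\cH-C .$$
This proves the inequality with $A'$ in place of $A$. It follows for $A$ because $H(A'\setminus A)\ge0$ and $c_0\le1$.
\end{proof}

\subsection{Reduction to the Chow energy}

\begin{thm}\label{thm:red}
Let $\e\le1/P$.
\begin{itemize}
\item[(i)] Every $T$--invariant K\"ahler potential on $(Y,L_\e)$ has a $T^{\mathbb C}$--translate $\Phi$ such that, for some $\zeta\in\fp$,
$$\cM(\Phi)\ge\e^{k-1}\cC(\zeta)+P^{-1}\bar d(\Phi,\f_\zeta)-P\e^k|\zeta|-C_* .$$
\item[(ii)] For every $\zeta\in\fp$ there is a $T$--invariant K\"ahler potential $\Phi$ with
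$$\cM(\Phi)\le\e^{k-1}\cC(\zeta)+P\e^k|\zeta|+C_*,\qquad\bar d(\Phi,\f_\zeta)\le P\e^k|\zeta|+C_* .$$
\end{itemize}
\end{thm}

\begin{proof}
(i) Choose $\zeta\in\fz$ minimizing $H_\zeta(\mu,M)$ up to $1$. After a translation by $T^{\mathbb C}$ we may assume $\zeta\in\fp$. Let $A$ be given by proposition \ref{prop:near}. As $k\ge2$, we have $\mu(A)\le\e$. Formula \eqref{eq:dec} and propositions \ref{prop:near} and \ref{prop:far} give
\begin{align*}
\cM(\Phi)-f_{\ell_Y}(\zeta)&\ge\frac{H(A)}{m+1}+c_0H(M\setminus A)-4\eta\cH-P\e^k|\zeta|-C\\
&\ge4\eta\cH-P\e^k|\zeta|-C_* ,
\end{align*}
since $\min(c_0,\frac1{m+1})\ge8\eta$. We conclude by \eqref{eq:basic} and proposition \ref{prop:ref}.

(ii) Let $\f$ be the largest $\Om$--psh function with $\f+\e\psi\le0$. By \eqref{eq:env}, $\MA(\f)$ is the restriction of $\om^n$ to a subset, so the entropy term in \eqref{eq:dec} vanishes. We have $0\le\f\le\e|\psi|$. By \eqref{eq:d1}, \eqref{eq:hold} and lemma \ref{lem:psi}, both $d_1(\f,0)$ and $\cR_Y(\f)$ are at most $P\e^k|\zeta|+C_*$. Lemma \ref{lem:mean} with $s=1$ gives $\f\le P\e|\zeta|+C_*$, so $E^Z(\f)\le P\e^k|\zeta|+C_*$ by \eqref{eq:smallmass}. By proposition \ref{prop:ref}, $\f_\zeta+\f$ satisfies both inequalities.

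To get a smooth potential, approximate $\MA(\f)$ almost everywhere by smooth $T$--invariant volume forms on $Y$ with the same mass and with uniformly bounded densities. Their potentials are smooth by Yau's theorem and, suitably normalized, converge uniformly to $\f$. All the terms in \eqref{eq:dec} converge.
\end{proof}

\section{Proofs of theorems \ref{thm:main} and \ref{thm:exist}}

It remains to compare the two norms. We write again $\om$ for $\om_0$, and we take $\Om_0$ as the base point on $Y$.

\begin{lem}\label{lem:norm}
For $\zeta\in\fp$ and any $T$--invariant potential $\Phi$,
$$\big|\,\|\Phi\|-\|\zeta\|\,\big|\le\bar d(\Phi,\f_\zeta)+P\e\|\zeta\|+C_* .$$
\end{lem}

\begin{proof}
By the triangle inequality we may take $\Phi=\f_\zeta$, so that $\|\Phi\|=\inf_{\xi\in\ft,\,c\in\mathbb R}d_1(\f_{\zeta+\xi}+c,0)$. Fix $\xi$ and $c$. Put $a=\rho_{\zeta+\xi}+c$ and $s=d_1(a,0)=\int|h_{\zeta+\xi}+c|\om^n$. It suffices to prove
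$$|d_1(\f_{\zeta+\xi}+c,0)-s|\le P\e s+C_* .$$
We have $|\zeta+\xi|+|c|\le Cs$. So $|a|\le Cs$, and $\f_{\zeta+\xi}+c$ is within $P\e s$ of $(1-\tau)a$ in the uniform norm. We may thus replace the former by the latter.

Let $p_M$ be the $\om$--psh envelope of $\min(a,0)$, and let $p_Y$ be the $\Om_0$--psh envelope of $\min((1-\tau)a,0)$. The function $p'=(1-\tau)p_M$ is $\Om_0$--psh, and $p_Y+\e\psi_0$ is $\om$--psh. Hence $p'\le p_Y\le p'+\e|\psi_0|+C\tau s$. By concavity of $E$ and \eqref{eq:CLN},
$$0\le E_{\Om_0}(p_Y)-E_{\Om_0}(p')\le\int(p_Y-p')\MA(p')\le P\e s+C_* .$$
Finally $|E_{\Om_0}((1-\tau)b)-E_\om(b)|\le C\tau\sup|b|$ for bounded $\om$--psh $b$, by expansion in $\tau$. Apply this to $b=a$ and $b=p_M$, and use the definition of $d_1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
If $\fp=0$, theorem \ref{thm:red}(i) gives $\cM\ge P^{-1}\|\cdot\|-C_*$, as required. Let $\fp\ne0$, so that $|\sCW|\le P$.

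Apply theorem \ref{thm:red}(i), and lemma \ref{lem:KN} with $s=\sCW-\e$. We get
$$\cM(\Phi)\ge(\e^{k-1}\sCW-P\e^k)\|\zeta\|+P^{-1}\bar d(\Phi,\f_\zeta)-C_* .$$
By lemma \ref{lem:norm}, $\|\zeta\|$ differs from $\|\Phi\|$ by at most $2\bar d(\Phi,\f_\zeta)+P\e\|\Phi\|+C_*$. The coefficient of $\|\zeta\|$ is at most $P\e^{k-1}$ in absolute value. So when we replace $\|\zeta\|$ by $\|\Phi\|$, the loss in $\bar d$ is absorbed by the term $P^{-1}\bar d$, for $\e$ below an inverse polynomial in $m$. Thus
$$\cM(\Phi)\ge(\e^{k-1}\sCW-P\e^k)\|\Phi\|-C_* .$$
Both sides are $T^{\mathbb C}$--invariant, so this is the lower bound for $\sigma(Y,L_\e)$.

For the upper bound take $\zeta\in\fp$ with $\|\zeta\|=1$. Let $\Phi_t$ be given by theorem \ref{thm:red}(ii) for $t\zeta$. Since $\cC(t\zeta)\le t\wCW(\zeta)$,
$$\cM(\Phi_t)\le t\big(\e^{k-1}\wCW(\zeta)+P\e^k\big)+C_*,\qquad\big|\,\|\Phi_t\|-t\,\big|\le P\e t+C_* .$$
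Letting $t\to\infty$ gives $\sigma(Y,L_\e)\le\e^{k-1}\wCW(\zeta)+P\e^k$. Now take the infimum over $\zeta$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:exist} and corollary \ref{cor:smooth}]
In both cases $T$ satisfies the hypothesis of lemma \ref{lem:gap}. By that lemma and theorem \ref{thm:main}, if $\sCW\ne0$ and $r\ge P$, then $\sigma(Y,L_{1/r})$ is non--zero and has the sign of $\sCW$.

A coercive K--energy gives a cscK metric \cite{CC}, and a cscK metric makes the K--energy bounded below \cite{BDL}. This proves (i). When $T$ is maximal, an extremal metric exists if and only if the relative K--energy is coercive modulo $T^{\mathbb C}$ on $T$--invariant potentials \cite{CC,He,AJL}. This proves (ii). The corollary follows from lemma \ref{lem:compl}.
\end{proof}

\end{document}
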